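\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathrm{I}}

\title{Thinness and freeness of integer matrix groups are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
For every $N\geq 4$, we prove that no algorithm decides whether a finitely generated Zariski-dense subgroup of $\SL_N(\Z)$ is thin, or whether a finite set of matrices generates $\SL_N(\Z)$. For $N\geq 8$ this remains true under the promise that the matrices either generate $\SL_N(\Z)$ or freely generate a free group. In particular, the freeness problem for groups of integer matrices is undecidable.

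We also prove that, for $N\geq 4$, no algorithm decides whether finitely many rational matrices generate a discrete or a dense subgroup of $\SL_N(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\geq 2$ be an integer. A subgroup of $\SL_N(\Z)$ is {\em thin} if it is Zariski-dense in $\SL_N$ and has infinite index in $\SL_N(\Z)$. We call it {\em profinitely dense} if it maps onto $\SL_N(\Z/n\Z)$ for every $n$. A {\em transvection} is a unipotent matrix $g$ such that $g-\I$ has rank one. By an algorithm we mean a Turing machine whose input is a finite list of rational matrices.

Monodromy groups and other Zariski-dense groups are usually given by generators, and it is often very hard to tell whether they are thin; see \cite{Sarnak, KLLR}, and \cite{BT, SinghV} for the hypergeometric case. Zariski density can be tested, and so can the images in congruence quotients \cite{DFH}. Finite index, when it holds, is confirmed by coset enumeration. Whether thinness itself is decidable is a basic question of the subject, see \cite{DFH, KDK}. In this paper we answer it negatively in every dimension at least four.

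\begin{theorem}\label{thm-thin} Let $N\geq 4$. There exist a finite set $S\subset \SL_N(\Z)$, generating a Zariski-dense and profinitely dense subgroup, and a computable sequence $(T_m)_{m\geq 1}$ of transvections in $\SL_N(\Z)$, such that:
\begin{enumerate}
\item each group $\Gamma_m:=\langle S,T_m\rangle$ is either thin or equal to $\SL_N(\Z)$, and
\item the set $\{m: \Gamma_m=\SL_N(\Z)\}$ is not recursive.
\end{enumerate}
In particular, no algorithm decides whether a finitely generated Zariski-dense subgroup of $\SL_N(\Z)$ is thin, and no algorithm decides whether a finite set generates $\SL_N(\Z)$.
\end{theorem}

Both problems are decidable for $N=2$, since $\SL_2(\Z)$ is virtually free, so only $N=3$ is left. The closest earlier results are Mihailova's theorem \cite{Mihailova}, which shows that the membership problem in $\SL_N(\Z)$ is undecidable for $N\geq 4$, and Miller's theorem \cite{Miller} that the generation problem in a product of two free groups is undecidable. The subgroups occurring there lie in $\SL_2(\Z)\times \SL_2(\Z)$, so they always have infinite index in $\SL_N(\Z)$ and are never Zariski-dense in $\SL_N$.

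From dimension eight on, the thin groups in the sequence can be made free.

\begin{theorem}\label{thm-free} Let $N\geq 8$. In Theorem \ref{thm-thin} one can choose $S$ and $(T_m)$ so that every thin $\Gamma_m$ is a free group with basis $S\cup\{T_m\}$. In particular, no algorithm decides whether a finitely generated subgroup of $\SL_N(\Z)$ is free.
\end{theorem}

The same conclusion follows for every property which distinguishes nonabelian free groups from $\SL_N(\Z)$, such as being torsion-free, being Gromov-hyperbolic or having property (T). Freeness of integer matrix {\em semigroups} was shown to be undecidable by Klarner--Birget--Satterfield \cite{KBS}. For groups, Breuillard--Kocharyan \cite{BK} proved that the stabilizer and zero-in-the-corner problems are undecidable. We are not aware of an earlier solution of the freeness problem for matrix groups. At the cost of a larger dimension, two generators suffice.

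\begin{corollary}\label{cor-two} For every sufficiently large $N$, no algorithm decides whether two matrices in $\SL_N(\Z)$ generate a free group.
\end{corollary}

\subsection*{Discreteness of rational matrix groups} Kapovich \cite{Kapovich} proved that discreteness of subgroups of $\mathsf{PSL}_2(\mathbb{C})$ is undecidable in the Blum--Shub--Smale model, where the entries are arbitrary complex numbers. In higher rank we obtain undecidability in the usual sense.

\begin{theorem}\label{thm-disc} Let $N\geq 4$. There is no algorithm which, given a finite subset of $\SL_N(\Z[\frac12])$ generating a Zariski-dense subgroup that is either discrete or dense in $\SL_N(\R)$, decides which of the two holds.
\end{theorem}

The proofs start from an idea of Tsouvalas \cite[Lem. 2.1 \& Prop. 2.3]{Tso}, who uses it to embed free products discretely over nonarchimedean fields: if a single matrix coefficient is comparable to the norm on all non-trivial elements of a group $H$, then one can play ping-pong against the whole of $H$, whatever its structure. See \cite{DGK} for free products over $\R$ and $\Z$, and \cite{DT} for the detection of subgroups by matrix entries. We construct such a coefficient for a product $H$ of free groups, and use it to choose transvections that play ping-pong with $H$ except at one prescribed place, where two of them generate a Heisenberg group. After conjugating one of these two by $g\in H$, the exceptional place is reachable from a Mihailova subgroup $P<H$ exactly when $g\in P$. If it is not reachable we get a free product. If it is, we get all of $\SL_N(\Z)$. For this last step we follow Gelander--Meiri \cite{GM}, who combined profinitely dense Schottky groups of transvections with an arithmeticity criterion of Venkataramana \cite{Venky} to study maximal subgroups. Finitely generated profinitely dense free subgroups go back to \cite{SoiferV}.

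\section{Preliminary lemmas}

We equip $\R^N$ and its dual with the Euclidean norm, and matrices with the operator norm. Thus $\|h\|\geq 1$ for $h\in \SL_N(\R)$, and $\|h\otimes h'\|=\|h\|\,\|h'\|$. The canonical basis is $(e_i)$ and its dual basis is $(e_i^*)$. For a vector $v$ and a covector $\varphi$, we write $v\varphi$ for the matrix $y\mapsto \varphi(y)v$.

A {\em flag} is a pair $f=(v,\varphi)$ of a nonzero vector and a nonzero covector with $\varphi(v)=0$, each taken up to scale. Rational flags are dense in the space of flags. For a rational flag we choose $v$ and $\varphi$ integral and primitive, and set
$$\tau_f(s):=\I+s\,v\varphi, \qquad s\in \R.$$
Then $\tau_f(s)\tau_f(s')=\tau_f(s+s')$ and $g\tau_f(s)g^{-1}=\I+s\,(gv)(\varphi g^{-1})$. Two flags $(v,\varphi)$ and $(v',\varphi')$ are {\em transverse} if $\varphi(v')\neq 0$ and $\varphi'(v)\neq 0$. The flags transverse to a given one form an open dense set.

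We say that a pair $(v,\varphi)$, not necessarily a flag, {\em controls} a set $X\subset \SL_N(\R)$ if there is $c>0$ with
$$|\varphi(hv)|\geq c\,\|h\| \qquad \forall\ h\in X.$$
This is invariant under rescaling $v$ and $\varphi$. It is an {\em open} condition on $(v,\varphi)$, because
$$|\varphi'(hv')-\varphi(hv)|\leq \big(\|\varphi'-\varphi\|\,\|v'\|+\|\varphi\|\,\|v'-v\|\big)\|h\|.$$
If $(v,\varphi)$ controls $X$ and $\varphi(v)\neq 0$, then it also controls $X\cup\{\I\}$.

Throughout, $F$ is the subgroup of $\SL_2(\Z)$ generated by
$$A:=\begin{pmatrix}2&3\\1&2\end{pmatrix},\qquad B:=\begin{pmatrix}5&24\\1&5\end{pmatrix}.$$
The group $F\times F$ acts on $\Z^4=\Z^2\otimes \Z^2$ by $(h,h')\mapsto h\otimes h'$. Set
$$w:=13\,e_1\otimes e_1+e_1\otimes e_2+e_2\otimes e_1,\qquad \omega:=e_2^*\otimes e_2^*.$$

\begin{lemma}\label{lem-coeff} The group $F$ is free on $A,B$, and the flag $(e_1,e_2^*)$ controls $F\smallsetminus\{1\}$. The group $F\times F$ acts faithfully on $\Z^4$, and the flag $(w,\omega)$ controls $(F\times F)\smallsetminus\{1\}$.
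\end{lemma}

\begin{proof} On $\R\cup\{\infty\}$ we have $A^{\pm1}(z)=\pm2-\frac{1}{z\pm 2}$ and $B^{\pm1}(z)=\pm5-\frac{1}{z\pm 5}$. Let $J_a:=[a-1,a+1]$. The intervals $J_{\pm2},J_{\pm5}$ are disjoint, $A^{\pm1}$ maps the complement of $J_{\mp2}$ into $J_{\pm2}$, and $B^{\pm1}$ maps the complement of $J_{\mp5}$ into $J_{\pm5}$. Hence every non-empty reduced word $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in $A,B$ sends $\infty$ into $[-6,6]$, and so does its inverse. This shows that $F$ is free and that
$$|c|\geq 1,\qquad |a|,|d|\leq 6|c|,\qquad |b|=\frac{|ad-1|}{|c|}\leq 37|c|.$$
Therefore $|e_2^*(he_1)|=|c|\geq \frac{1}{38}\|h\|$.

If $h,h'\in F$ have bottom rows $(c,d)$ and $(c',d')$, then
$$\omega\big((h\otimes h')w\big)=13cc'+cd'+dc'.$$
This equals $c$ when $h'=1$ and $c'$ when $h=1$. When $h,h'\neq 1$, its absolute value is at least $(13-6-6)|cc'|$. So it has absolute value at least $38^{-2}\|h\otimes h'\|$ for all $(h,h')\neq (1,1)$. Since $\omega(w)=0$, the action is faithful.
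\end{proof}

The next lemma is the ping-pong estimate, in the spirit of \cite[Prop. 2.3]{Tso}.

\begin{lemma}\label{lem-pp} Let $0<c\leq 1$ and $k\geq 0$. Let $u_1,\ldots,u_{k+1}$ be unit vectors, $\psi_0,\ldots,\psi_k$ unit covectors and $h_0,\ldots,h_k\in \SL_N(\R)$, with
$$|\psi_j(h_ju_{j+1})|\geq c\,\|h_j\|,\qquad 0\leq j\leq k.$$
If $s_1,\ldots,s_k$ are real numbers with $|s_j|\geq 6/c^2$, then the matrix
$$\gamma:=h_0(\I+s_1u_1\psi_1)h_1\cdots(\I+s_ku_k\psi_k)h_k$$
satisfies $|\psi_0(\gamma u_{k+1})|\geq c/2$.
\end{lemma}

\begin{proof} Set $y_{k+1}:=u_{k+1}$ and $y_j:=(\I+s_ju_j\psi_j)h_jy_{j+1}$ for $1\leq j\leq k$. We show by downward induction that
\begin{equation}\label{eq-cone} y_j=\mu_j(u_j+\epsilon_j)\quad\text{with}\quad |\mu_j|\geq 1,\ \ \|\epsilon_j\|\leq c/2.\end{equation}
This is clear for $j=k+1$. If it holds for $j+1$, then $z:=h_jy_{j+1}$ satisfies
\begin{equation}\label{eq-step} \|z\|\leq \tfrac32|\mu_{j+1}|\,\|h_j\|,\qquad |\psi_j(z)|\geq \tfrac c2|\mu_{j+1}|\,\|h_j\|.\end{equation}
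For $j\geq 1$ we have $y_j=s_j\psi_j(z)u_j+z$, so we take $\mu_j:=s_j\psi_j(z)$ and $\epsilon_j:=z/\mu_j$. Then $|\mu_j|\geq 3|\mu_{j+1}|$ and $\|\epsilon_j\|\leq 3/(c|s_j|)\leq c/2$, which proves (\ref{eq-cone}). The lemma is the second inequality of (\ref{eq-step}) for $j=0$.
\end{proof}

We also need generating sets of transvections whose flags are confined to a small open set.

\begin{lemma}\label{lem-gen} Let $N\geq 3$, let $\mathcal{O}$ be a non-empty open set of flags and $\mathcal{F}$ a finite set of flags. There is a finite set $\mathcal{G}\subset\mathcal{O}$ of rational flags, transverse to each other and to all members of $\mathcal{F}$, such that $\{\tau_f(1):f\in\mathcal{G}\}$ generates $\SL_N(\Z)$.
\end{lemma}

\begin{proof} After shrinking $\mathcal{O}$, all of its flags are transverse to the members of $\mathcal{F}$. List the flags $(e_i,e_j^*)$, $i\neq j$, as $(u_1,\chi_1),\ldots,(u_l,\chi_l)$. Choose a rational flag $f=(v,\varphi)\in\mathcal{O}$ transverse to all of them and let $U:=\tau_f(1)$. For $n\in\mathbb{N}$ and $1\leq a\leq l$ consider the flag
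$$f_a:=\big(U^{an}u_a,\ \chi_aU^{-an}\big)=\big(u_a+an\varphi(u_a)v,\ \chi_a-an\chi_a(v)\varphi\big).$$
It is transverse to $f$ and converges to $f$ as $n\to\infty$. For $a\neq b$,
$$(\chi_aU^{-an})(U^{bn}u_b)=\chi_a(u_b)+(b-a)n\,\chi_a(v)\varphi(u_b)$$
is nonzero when $n$ is large. So for large $n$ the flags $f,f_1,\ldots,f_l$ lie in $\mathcal{O}$ and are pairwise transverse. The group generated by $U$ and the matrices $\tau_{f_a}(1)=U^{an}(\I+u_a\chi_a)U^{-an}$ contains all elementary matrices, hence it is $\SL_N(\Z)$.
\end{proof}

The last lemma is a form of Venkataramana's criterion \cite{Venky}, see also \cite{GM}. We include a proof. It relies on the following theorem of Tits \cite{Tits} and Bass--Milnor--Serre \cite{BMS}: for $N\geq 3$ and $n\geq 1$, the group $\mathsf{E}(n)$ generated by the matrices $\I+n\,e_ie_j^*$, $i\neq j$, contains the principal congruence subgroup of level $n^2$ in $\SL_N(\Z)$.

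\begin{lemma}\label{lem-arith} Let $N\geq 3$ and let $\Gamma<\SL_N(\Z)$ be Zariski-dense. Suppose that $\Gamma$ contains transvections $\I+v\alpha$ and $\I+u\beta$, with $u,v,\alpha,\beta$ rational, such that $\beta(v)=0$ and $\alpha(u)\neq 0$. Then $\Gamma$ contains a principal congruence subgroup.
\end{lemma}

\begin{proof} For nonzero $y\in\Q^N$, let $y^{\perp}$ be the space of rational covectors vanishing on $y$, and let $D(y)$ be the set of $\psi\in y^\perp$ such that $\I+n\,y\psi\in\Gamma$ for some integer $n\geq 1$. This is a $\Q$-subspace of $y^\perp$, and $D(\gamma y)=D(y)\gamma^{-1}$ for $\gamma\in\Gamma$. We claim that
\begin{equation}\label{eq-comm} D(y')\cap y^\perp\subset D(y)\quad\text{whenever } \psi(y')\neq 0 \text{ for some } \psi\in D(y).\end{equation}
Indeed, let $\chi\in D(y')\cap y^\perp$ and choose $n\geq 1$ so that $\I+X,\I+Y\in\Gamma$, where $X:=n\,y\psi$ and $Y:=n\,y'\chi$. Since $X^2=Y^2=YX=0$,
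$$(\I+X)(\I+Y)(\I-X)(\I-Y)=\I+XY=\I+n^2\psi(y')\,y\chi,$$
so $\chi\in D(y)$.

By (\ref{eq-comm}) with $y=v$ and $y'=u$, the space $D(v)$ contains $\alpha$ and $\beta$. These are linearly independent, as $\alpha(u)\neq 0=\beta(u)$. Suppose that $D(v)\neq v^\perp$. Then $D(v)$ annihilates a vector $z$ which is not proportional to $v$. For $\gamma\in\Gamma$ the covector
$$\chi_\gamma:=\alpha(\gamma^{-1}v)\,\beta\gamma^{-1}-\beta(\gamma^{-1}v)\,\alpha\gamma^{-1}$$
lies in $D(\gamma v)\cap v^\perp$. If $\alpha(\gamma v)\neq 0$, then (\ref{eq-comm}) gives $\chi_\gamma\in D(v)$, hence $\chi_\gamma(z)=0$. Thus the regular function $\gamma\mapsto\alpha(\gamma v)\chi_\gamma(z)$ vanishes on $\Gamma$, and therefore on $\SL_N$. Neither factor vanishes identically, because $\SL_N$ acts transitively on pairs of independent vectors. This contradicts the irreducibility of the variety $\SL_N$.

It follows that $D(y)=y^\perp$ for every $y\in\Gamma v$. By Zariski density, $\Gamma v$ contains a basis $y_1,\ldots,y_N$ of $\Q^N$. If $(y_j^*)$ is the dual basis, there is $n\geq 1$ with $\I+n\,y_iy_j^*\in\Gamma$ for all $i\neq j$. Hence $\Gamma$ contains $b\,\mathsf{E}(n)b^{-1}$ for some $b\in\mathsf{GL}_N(\Q)$. If $d\geq 1$ is an integer such that $db$ and $db^{-1}$ are integral, then $\Gamma$ contains the principal congruence subgroup of level $n^2d^2$.
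\end{proof}

\section{Proof of Theorem \ref{thm-thin}}

All the results of the introduction are deduced from the following dichotomy.

\begin{theorem}\label{thm-main} Let $N\geq 3$, let $H<\SL_N(\Z)$ and let $K,L$ be normal subgroups of $H$. Suppose that $f_1=(v_1,\varphi_1)$ and $f_2=(v_2,\varphi_2)$ are rational flags such that:
\begin{itemize}
\item[(i)] $(v_1,\varphi_1)$ and $(v_2,\varphi_2)$ control $H\smallsetminus L$;
\item[(ii)] $(v_1,\varphi_2)$ and $(v_2,\varphi_1)$ control $H\smallsetminus K$;
\item[(iii)] $\varphi_1(hv_2)=0$ and $\varphi_2(hv_1)\neq 0$ for every $h\in K$.
\end{itemize}
Then there exist transvections $t_1,\ldots,t_r\in\SL_N(\Z)$ and $t_{r+1}\in\SL_N(\Z[\frac12])$ with the following properties. The group $\langle t_3,\ldots,t_r\rangle$ is Zariski-dense and profinitely dense. For every $g\in H$ and every subgroup $Q<H$ with $Q\cap L=\{1\}$, the groups
$$\Gamma:=\big\langle Q,\ t_1,\ gt_2g^{-1},\ t_3,\ldots,t_r\big\rangle,\qquad \Gamma':=\langle\Gamma,t_{r+1}\rangle$$
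satisfy:
\begin{enumerate}
\item if $g\in QK$, then $\Gamma=\SL_N(\Z)$ and $\Gamma'=\SL_N(\Z[\frac12])$;
\item if $g\notin QK$, then $\Gamma'$ is discrete in $\SL_N(\R)$ and
$$\Gamma'=Q\ast\langle t_1\rangle\ast\langle gt_2g^{-1}\rangle\ast\langle t_3\rangle\ast\cdots\ast\langle t_{r+1}\rangle.$$
\end{enumerate}
\end{theorem}

\begin{proof} {\em Choice of the transvections.} By (i), (ii) and openness, $f_1$ has an open neighborhood $\mathcal{O}$ in the space of flags such that, for all $(v,\varphi),(v',\varphi')\in\mathcal{O}$, the pair $(v',\varphi)$ controls $H\smallsetminus L$ and the pairs $(v,\varphi_2)$, $(v_2,\varphi)$ control $H\smallsetminus K$. Applying Lemma \ref{lem-gen} twice, we find two families $f_3,\ldots,f_p$ and $f_{p+1},\ldots,f_r$ of rational flags in $\mathcal{O}$ such that the matrices $\tau_{f_i}(1)$ of each family generate $\SL_N(\Z)$, and such that $f_1,f_3,\ldots,f_r$ are pairwise transverse. Choose two more rational flags $f_0,f_{r+1}\in\mathcal{O}$, transverse to these and to each other. Write $f_i=(v_i,\varphi_i)$. The flag $f_0$ will only serve to test products.

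For $i,j\in\{0,\ldots,r+1\}$ and $h\in H$, call the triple $(i,h,j)$ {\em admissible} in each of the following cases:
\begin{itemize}
\item[(a)] both or neither of $i,j$ equal $2$, and $h\notin L$;
\item[(b)] neither of $i,j$ equals $2$, $i\neq j$, and $h=1$;
\item[(c)] exactly one of $i,j$ equals $2$, and $h\notin K$.
\end{itemize}
There are finitely many pairs $(i,j)$. So by (i), the choice of $\mathcal{O}$ and transversality, there is $0<c\leq 1$ such that
\begin{equation}\label{eq-adm} |\varphi_i(hv_j)|\geq c\,\|\varphi_i\|\,\|v_j\|\,\|h\|\quad\text{for every admissible }(i,h,j).\end{equation}
Fix an integer $\lambda\geq 6/c^2$ and set
$$t_i:=\tau_{f_i}(\lambda)\ \ (1\leq i\leq p),\qquad t_i:=\tau_{f_i}(\lambda+1)\ \ (p<i\leq r),\qquad t_{r+1}:=\tau_{f_{r+1}}(\lambda+\tfrac12).$$
None of these choices depends on $Q$ or $g$.
\medskip

\noindent {\em Density.} Let $\Lambda:=\langle t_3,\ldots,t_r\rangle$. The Zariski closure of $\langle t_i\rangle$ contains $\tau_{f_i}(1)$. Hence the Zariski closure of $\Lambda$ contains $\SL_N(\Z)$, and $\Lambda$ is Zariski-dense.

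Let $n=n_1n_2$, where $n_1$ is a prime power coprime to $n_2$. Choose $\mu\in\{\lambda,\lambda+1\}$ coprime to $n_1$, and an integer $s$ divisible by $\mu n_2$ with $s\equiv 1 \pmod{n_1}$. For each flag $f_i$ of the family which was given the exponent $\mu$, the matrix $\tau_{f_i}(s)$ lies in $\Lambda$. It is congruent to $\tau_{f_i}(1)$ modulo $n_1$ and to $\I$ modulo $n_2$. Thus the image of $\Lambda$ in $\SL_N(\Z/n_1\Z)\times\SL_N(\Z/n_2\Z)$ contains the first factor. Letting $n_1$ vary, we see that $\Lambda$ maps onto $\SL_N(\Z/n\Z)$.
\medskip

\noindent {\em Proof of (1).} Write $g=qh$ with $q\in Q$ and $h\in K$. Then $\Gamma$ contains
$$q^{-1}(gt_2g^{-1})q=\I+\lambda\,(hv_2)(\varphi_2h^{-1})\quad\text{and}\quad t_1=\I+\lambda\,v_1\varphi_1.$$
By (iii), $\varphi_1(hv_2)=0$ and $\varphi_2(h^{-1}v_1)\neq 0$. Lemma \ref{lem-arith} shows that $\Gamma$ contains a principal congruence subgroup. Since $\Gamma$ is profinitely dense, $\Gamma=\SL_N(\Z)$.

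It follows that $\Gamma'$ contains $\I+\frac12v_{r+1}\varphi_{r+1}$. As $v_{r+1}$ and $\varphi_{r+1}$ are primitive and $\varphi_{r+1}(v_{r+1})=0$, there is a basis of $\Z^N$ whose first vector is $v_{r+1}$ and whose second coordinate function is $\varphi_{r+1}$. Because $N\geq 3$, we may reorder it and change the sign of a third vector to see that this matrix is conjugate in $\SL_N(\Z)$ to each $\I+\frac12e_ie_j^*$, $i\neq j$. Taking commutators, $\Gamma'$ contains all elementary matrices over the Euclidean ring $\Z[\frac12]$. Hence $\Gamma'=\SL_N(\Z[\frac12])$.
\medskip

\noindent {\em Proof of (2).} Set $g_2:=g$ and $g_i:=1$ for $i\neq 2$. A non-trivial element of the abstract free product in (2) maps to a matrix of the form
$$\gamma=q_0\,\big(g_{i_1}t_{i_1}^{n_1}g_{i_1}^{-1}\big)\,q_1\cdots\big(g_{i_k}t_{i_k}^{n_k}g_{i_k}^{-1}\big)\,q_k,$$
where $k\geq 0$, $q_j\in Q$, $1\leq i_j\leq r+1$ and $n_j\neq 0$. Put $i_0:=i_{k+1}:=0$. The word being reduced and non-empty means that $q_j\neq 1$ whenever $i_j=i_{j+1}$, for $0\leq j\leq k$. Setting $h_j:=g_{i_j}^{-1}q_jg_{i_{j+1}}\in H$, we have
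$$\gamma=h_0\,t_{i_1}^{n_1}\,h_1\cdots t_{i_k}^{n_k}\,h_k.$$

We check that every triple $(i_j,h_j,i_{j+1})$ is admissible. If neither index equals $2$, then $h_j=q_j$; either $q_j\neq 1$, so that $q_j\notin L$, or $q_j=1$ and the indices are distinct. If both equal $2$, then $h_j=g^{-1}q_jg$ with $q_j\neq 1$, and $h_j\notin L$ because $L$ is normal. If exactly one equals $2$, then $h_j$ is $q_jg$ or $g^{-1}q_j$, and $h_j\notin K$ because $g\notin QK$.

Now let $u_j:=v_{i_j}/\|v_{i_j}\|$ and $\psi_j:=\varphi_{i_j}/\|\varphi_{i_j}\|$. Nonzero integral vectors have norm at least $1$, so $t_{i_j}^{n_j}=\I+s_ju_j\psi_j$ with $|s_j|\geq\lambda$. By (\ref{eq-adm}) and Lemma \ref{lem-pp}, $|\psi_0(\gamma u_{k+1})|\geq c/2$. On the other hand $\psi_0(u_{k+1})=0$, since $\varphi_0(v_0)=0$. Therefore
$$\|\gamma-\I\|\geq c/2.$$
This shows both that the free product embeds and that its image is discrete.
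\end{proof}

We now recall Mihailova's construction \cite{Mihailova}. By the Novikov--Boone theorem and the Higman--Neumann--Neumann embedding theorem, there is a finitely presented group with two generators and unsolvable word problem \cite[Ch. IV]{LS}. Write it as $G=F/\langle\!\langle R_1,\ldots,R_l\rangle\!\rangle$ and let
$$P:=\big\{(x,y)\in F\times F: x\text{ and }y\text{ have the same image in }G\big\}.$$
Since $(x,y)=(xy^{-1},1)(y,y)$, the group $P$ is generated by $(A,A)$, $(B,B)$ and the elements $(R_j,1)$. Fix a computable enumeration $(x_m)_{m\geq 1}$ of the reduced words in $A,B$. The set
$$E:=\{m:(x_m,1)\in P\}=\{m:x_m\text{ is trivial in }G\}$$
is recursively enumerable and not recursive.

\begin{proof}[Proof of Theorem \ref{thm-thin}] Let $H:=F\times F$ act on $\Z^N=\Z^4\oplus\Z^{N-4}$, trivially on the second summand, and let $K=L=\{1\}$. Extend $w$ and $\omega$ by zero. By Lemma \ref{lem-coeff}, the flag $(v_1,\varphi_1):=(w,\omega)$ controls $H\smallsetminus\{1\}$.

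Choose a rational vector $v_2$ close to $w$, not proportional to $w$, with $\omega(v_2)=0$. Then choose a small rational covector $\chi$ with $\chi(v_2)=0$ and $\chi(w)\neq 0$, and set $\varphi_2:=\omega+\chi$. The pair $(v_2,\varphi_2)$ is a flag, and by openness all four pairs $(v_j,\varphi_i)$ control $H\smallsetminus\{1\}$. Moreover $\varphi_1(v_2)=0$ and $\varphi_2(v_1)=\chi(w)\neq 0$. So the hypotheses of Theorem \ref{thm-main} hold; let $t_1,\ldots,t_{r+1}$ be the transvections it provides.

Let $S$ consist of the above generators of $P$ together with $t_1,t_3,\ldots,t_r$, and set
$$T_m:=g_mt_2g_m^{-1},\qquad g_m:=(x_m,1)\in H.$$
The sequence $(T_m)$ is computable, since $T_m$ is an explicit word in finitely many fixed integer matrices. Apply Theorem \ref{thm-main} with $Q=P$ and $g=g_m$. If $m\in E$, then $\Gamma_m=\SL_N(\Z)$. If $m\notin E$, then $\Gamma_m$ is the free product of $P$ with a free group of rank $r$, so it maps onto $\Z$. Finite-index subgroups of $\SL_N(\Z)$, $N\geq 3$, have property (T) and hence finite abelianization \cite{Kazhdan}. Thus $\Gamma_m$ is thin in this case, and $\{m:\Gamma_m=\SL_N(\Z)\}=E$.
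\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-disc}] Keep the notation of the previous proof. The groups $\langle S,T_m,t_{r+1}\rangle$ are Zariski-dense. By Theorem \ref{thm-main}, such a group is discrete in $\SL_N(\R)$ if $m\notin E$, and it is the dense subgroup $\SL_N(\Z[\frac12])$ if $m\in E$.
\end{proof}

\section{The freeness problem}

The group $P$ is not free. We replace it by a free group mapping onto it, using a third tensor factor, and we arrange that the exceptional coefficient vanishes on the whole of that factor.

\begin{proof}[Proof of Theorem \ref{thm-free}] Let $H:=F\times(F\times F)$, with $(a,p)$ acting on $\Z^8=\Z^2\otimes\Z^4$ by $a\otimes p$, and trivially on a complement $\Z^{N-8}$. The action is faithful: if $a\otimes p=\I$ then $a$ is scalar, so $a=1$, and then $p=1$. Set
$$K:=F\times\{1\},\qquad L:=\{1\}\times(F\times F).$$

For a small rational $\delta>0$, consider in dimension two the flags
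$$(y_1,\xi_1):=(e_1,e_2^*),\qquad (y_2,\xi_2):=(e_1+\delta e_2,\ e_2^*-\delta e_1^*).$$
By Lemma \ref{lem-coeff} and openness, all four pairs $(y_j,\xi_i)$ control $F\smallsetminus\{1\}$. For $i\neq j$ we have $\xi_i(y_j)=\pm\delta$, so these two pairs control all of $F$.

In dimension four, set $w_2:=w$ and $\omega_1:=\omega$. Choose rational $w_1$ close to $w$ and $\omega_2$ close to $\omega$ such that $\omega_1(w_1)$, $\omega_2(w_2)$ and $\omega_2(w_1)$ are nonzero. Then the pairs $(w_1,\omega_1)$, $(w_2,\omega_2)$ and $(w_1,\omega_2)$ control all of $F\times F$. The pair $(w_2,\omega_1)$ controls $(F\times F)\smallsetminus\{1\}$, and $\omega_1(w_2)=0$.

Define $v_i:=y_i\otimes w_i$ and $\varphi_i:=\xi_i\otimes\omega_i$, extended by zero. These are flags, since $\xi_i(y_i)=0$. For $h=(a,p)\in H$ we have
$$\varphi_i(hv_j)=\xi_i(ay_j)\,\omega_i(pw_j),\qquad \|h\|=\|a\|\,\|p\|.$$
If $i=j$ and $a\neq 1$, or if $i\neq j$ and $p\neq 1$, the two factors are bounded below in absolute value by fixed positive multiples of $\|a\|$ and $\|p\|$. This gives (i) and (ii) of Theorem \ref{thm-main}. If $p=1$, then
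$$\varphi_1(hv_2)=\xi_1(ay_2)\,\omega_1(w_2)=0,\qquad \varphi_2(hv_1)=\xi_2(ay_1)\,\omega_2(w_1)\neq 0,$$
which gives (iii). Let $t_1,\ldots,t_r$ be the resulting integral transvections.

Let $p_1,\ldots,p_{l+2}$ be the generators of $P$, and let $Q<H$ be generated by
$$q_j:=(B^jAB^{-j},\,p_j),\qquad 1\leq j\leq l+2.$$
The first coordinates freely generate a subgroup of $F$. Hence $Q$ is free on the $q_j$ and $Q\cap L=\{1\}$. Also $QK=F\times P$, so $g_m:=(1,(x_m,1))$ lies in $QK$ if and only if $m\in E$. Set
$$S:=\{q_1,\ldots,q_{l+2},\,t_1,t_3,\ldots,t_r\},\qquad T_m:=g_mt_2g_m^{-1}.$$
By Theorem \ref{thm-main}, $\langle S,T_m\rangle$ equals $\SL_N(\Z)$ if $m\in E$. If $m\notin E$, it is free with basis $S\cup\{T_m\}$, and it is thin as in the proof of Theorem \ref{thm-thin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-two}] Take $N=8$ in Theorem \ref{thm-free} and let $n:=|S|$. The free group $F$ of rank two has a normal subgroup $F'$ of index $n$, which is free of rank $n+1$. Fix a basis of $F'$ and let $\sigma_m:F'\to\SL_8(\Z)$ send its first $n$ elements to the elements of $S$ and the last one to $T_m$. Let $\rho_m$ be the representation of $F$ induced from $\sigma_m$. The matrices $\rho_m(A)$ and $\rho_m(B)$ are computable from $m$. They are block monomial with blocks in $\SL_8(\Z)$, and the block size is even, so they lie in $\SL_{8n}(\Z)$. The kernel of $\rho_m$ is the intersection of the finitely many $F$-conjugates of $\ker\sigma_m$, each of which is normal in $F'$.

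If $m\notin E$, then $\sigma_m$ and $\rho_m$ are faithful, so $\rho_m(F)$ is free. Suppose that $m\in E$. Two non-trivial normal subgroups of a free group intersect non-trivially, since otherwise they would commute and the group would contain $\Z^2$. Hence $\ker\rho_m$ is non-trivial. As $F$ is Hopfian, $\rho_m(F)$ is not free of rank two. It is not cyclic either, because its subgroup $\rho_m(F')$ maps onto $\SL_8(\Z)$. So $\rho_m(F)$ is not free. This proves the corollary for $N=8n$, and larger $N$ follow by adding an identity block.
\end{proof}

\begin{remarks} (1) The complement of $E$ is not recursively enumerable. Consequently no system of finite, mechanically checkable certificates can establish the thinness of every finitely generated thin subgroup of $\SL_N(\Z)$, $N\geq 4$.

\smallskip
\noindent (2) For $N\geq 4$ there is no computable function of the entries of a generating set of $\SL_N(\Z)$ which bounds the word length of the elementary matrices in that set. Such a bound would decide the generation problem by a finite search.

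\smallskip
\noindent (3) Our method requires a finitely generated subgroup with unsolvable membership problem, and we know of none in $\SL_3(\Z)$. We leave open the thinness problem for $N=3$ and the freeness problem for $3\leq N\leq 7$.
\end{remarks}

\end{document}
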